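\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[subsubsection]{Example}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
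\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\ch}{ch}

\title{Equivariant resolutions on non-normal quasi-projective schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group in characteristic zero, acting on a quasi-projective scheme $X$. We prove that every $G$-equivariant coherent sheaf on $X$ is a quotient of a $G$-equivariant vector bundle. The same holds for every linear algebraic group if $X$ is seminormal. This removes the normality hypothesis from a theorem of Thomason and answers a question of Totaro for these actions. The bundles come from finite-dimensional representations of a periodic amalgam of special linear groups. An example shows that an ample family of line bundles would not suffice.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

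\subsection{Summary}

The ground field $k$ is algebraically closed and has characteristic zero. Let a linear algebraic group $G$ act on a scheme $X$ of finite type. The stack $[X/G]$ has the \emph{resolution property} if every $G$-equivariant coherent sheaf on $X$ is a quotient of a $G$-equivariant vector bundle. Totaro \cite[Question 3]{Totaro} asked whether $[X/G]$ inherits this property from $X$. Our main result (Theorem~\ref{thm-main}) is that it does whenever $X$ is quasi-projective and one of the following holds:
\begin{itemize}
\item $G$ is reductive. Here $X$ may be reducible and non-reduced.
\item $X$ is seminormal. Here $G$ is arbitrary.
\end{itemize}
No ample line bundle is assumed to be linearizable. We do not treat positive characteristic, or non-reductive groups acting on schemes which are not seminormal.

Thomason \cite{Thomason} proved the resolution property when $X$ has an ample family of $G$-linearized line bundles, and deduced it for normal schemes with an ample family; see \cite[Theorem 2.1]{Totaro}. On a non-normal projective variety, all linearized line bundles can be numerically trivial. Totaro \cite[\S 9]{Totaro} settled one such example, the nodal cubic with its $\gm$-action.

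\subsection{The idea of amalgamation}

Let $G$ be connected, with character group $M \simeq \BZ^r$. By work of Alexeev \cite[Theorem 4.3.1]{Alexeev} and Brion \cite{Brion}, a power of an ample line bundle $L$ on a seminormal variety becomes linearizable on an $M$-torsor $Y \to X$. The actions of $G$ and $M$ on it commute only up to scalars. Its sections therefore lead to an infinite-dimensional space $\bigoplus_{m \in M} V_m$, and the problem is to replace this space by something finite.

Locally on $Y$, the bundle $L^{-1}$ embeds in a finite sum $V_C = \bigoplus_{m \in C} V_m$. The associated graded bundle $L^{-1} \oplus (V_C/L^{-1})$ defines an $\SL(V_C)$-torsor, on which the troublesome scalars have no effect. These torsors are compatible as $C$ varies. Hence a finite-dimensional periodic representation of the system of groups $\SL(V_C)$ gives an equivariant vector bundle on $X$.

For $r = 1$, such a representation amounts to a representation of one reductive group with two isomorphic restrictions. For $r \ge 2$, one needs $r$ such isomorphisms, and they must commute. We find them one at a time (Section~\ref{sec:cubes}). At each step the earlier isomorphisms are placed inside the subgroup on which the restrictions must agree. That subgroup is then large and inexplicit, so we need a general criterion for matching restrictions (Section~\ref{sec:matching}).

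Matching restrictions is the subject of Bergman's amalgamation problem for compact groups \cite[Question 20]{Bergman}, where invariant metrics already appear as an obstruction. The problem was studied by Joswig, Kummer, Thom and Yun \cite{JKTY}, and Thom \cite{Thom} solved it for connected subgroups of rank one. We need subgroups of arbitrary rank, and we prove what we use.

\subsection{Applications}

In Section~\ref{sec:appl} we deduce the resolution property for bundles with fiber $X$ and structure group $G$. We also show that Thomason's theorem for ample \emph{families} becomes false without normality (Proposition~\ref{prop-counter}). So Totaro's question does require a hypothesis such as quasi-projectivity.

\section{Twisted linearizations}\label{sec:twisted}

\subsection{Basic definitions}

In this section $G$ is connected and $M = \Hom(G,\gm)$. Torsors and cohomology are taken in the \'etale topology.

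\begin{defn}
A \emph{twisted linearization} of a line bundle $L$ on $X$ consists of a $G$-equivariant $M$-torsor $\pi : Y \to X$ and a $G$-linearization of $\pi^*L$ such that
\[
g \circ m = m(g) \cdot (m \circ g) \qquad (g \in G,\ m \in M)
\]
on the total space of $\pi^*L$.
\end{defn}

\begin{ex}\label{ex-planes}
Cut each unit square of $\BR^2$ along its main diagonal and divide by $3\BZ^2$. The resulting triangulation of a torus defines a union $X \subset \BP^8$ of eighteen coordinate planes. The group $\gm^2$ acts on $X$, giving weight $m'-m$ to the ratio $x_{m'}/x_m$ of coordinates attached to adjacent vertices. A line bundle has the same degree $d$ on all the planes. If it is linearized, its weight at the fixed points changes by $\pm(3d,0)$ around a horizontal loop, so $d=0$. By contrast, $\oh(1)$ has a twisted linearization, with $Y$ given by the triangulation of $\BR^2$.
\end{ex}

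\begin{prop}\label{prop-twisted}
Let $X$ be a quasi-projective $G$-scheme. If $X$ is seminormal or $G$ is reductive, then some ample line bundle on $X$ has a twisted linearization.
\end{prop}

\subsection{Proof for seminormal schemes}\label{ss:seminormal}

We use Brion's theorem \cite[Theorem 1.1(i)]{Brion}: for any line bundle $L$ on a seminormal, possibly reducible, $G$-variety, a positive power of $L$ becomes linearizable on an $M$-torsor. Replace $L$ by this power.

For $U$ smooth over $X$, consider the families of isomorphisms $\phi_g : L_x \to L_{gx}$ over $G \times U$ with $\phi_1 = \mathrm{id}$. They exist \'etale locally on $X$, by Brion's theorem. Any two differ by a locally constant character of $G$, by Rosenlicht's lemma \cite[Lemma 2.6]{Brion}. So they form an $M$-torsor $Y$. For $h \in G$ put
\[
(h\phi)_g = \phi_{gh}\phi_h^{-1}, \qquad h \cdot (x,\phi,l) = (hx, h\phi, \phi_h l) \quad (l \in L_x).
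\]
These formulas define a twisted linearization. \qed

\subsection{Proof for reductive groups}

For a finite morphism $\nu : X' \to X$, let $K_\nu$ be the complex $\gm \to \nu_*\gm$ in degrees $0$ and $1$. We use the same symbol after base change. The next lemma is in the spirit of the theorem of Roberts and Singh on subintegral extensions \cite{RS}.

\begin{lem}\label{lem-linear}
Let $\nu$ be a finite bijective morphism of quasi-projective schemes. For each $i$ there are a vector space $A^i$ and group isomorphisms
\[
H^i(S \times X, K_\nu) \simeq A^i \otimes_k \oh(S),
\]
natural in the smooth affine scheme $S$.
\end{lem}
\begin{proof}
Call a functor of the form $A \otimes \oh(-)$ \emph{linear}. Every additive natural map between linear functors comes from a linear map: evaluate on $\BA^1$ and use that additive polynomials are linear. An extension of linear functors is also linear. Indeed, for each basis vector $a$ of the quotient, a lift of $a \otimes t$ over $\BA^1$ gives a natural section over $a \otimes \oh(-)$. Its failure to be additive is a symmetric polynomial $2$-cocycle, which is a coboundary in characteristic zero.

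By the long exact sequence, if the lemma holds for two of $\nu$, $\nu'$, $\nu \circ \nu'$, then it holds for the third. It holds for a closed embedding with square-zero ideal $I$, because then $K_\nu \simeq I$. So we may assume that $X$ and $X'$ are reduced. Then $\nu$ is birational. The conductor square identifies $K_\nu$ with the complex attached to the map of conductor subschemes, compatibly with flat base change. We conclude by induction on $\dim X$.
\end{proof}

Now let $G$ be reductive, and let $\nu : X' \to X$ be the seminormalization of $X_{\mathrm{red}}$. The action lifts to $X'$. By \ref{ss:seminormal}, there is an ample $L$ on $X$ such that $\nu^*L$ has a twisted linearization. Since $\nu$ is a universal homeomorphism, the underlying equivariant torsor comes from an equivariant torsor $Y \to X$.

Let $\CX = [X/G] = [Y/(G\times M)]$. The central extension of $G \times M$ by $\gm$ with commutator $m(g)$ defines a $\gm$-gerbe on $\CX$. Its trivializations are the line bundles on $X$ with a twisted linearization on $Y$. We have a trivialization over $[X'/G]$, and the obstruction to descending it is a class in $H^2(\CX, K_\nu)$. The image of this class in $H^2(X,K_\nu)$ is the obstruction to descending the line bundle $\nu^*L$, so it is zero.

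Consider the descent spectral sequence
\[
E_1^{p,i} = H^i(G^p \times X, K_\nu) = A^i \otimes \oh(G^p) \Longrightarrow H^{p+i}(\CX,K_\nu).
\]
The group $G(S)$ acts on $A^i \otimes \oh(S)$ additively and naturally in $S$. Evaluating on $S \times \BA^1$ shows that it acts $\oh(S)$-linearly. Thus $A^i$ is a rational $G$-module and the $i$-th row is its Hochschild complex. As $G$ is reductive, $H^2(\CX,K_\nu) \to H^2(X,K_\nu)$ is injective. We obtain a line bundle $L_1$ on $X$ with a twisted linearization and with $\nu^*L_1 \simeq \nu^*L$.

It remains to see that $L_1$ is ample. The bundle $P = L_1 \otimes L^{-1}$ comes from some $a \in A^1$. The class $a \otimes t$ gives a line bundle $\mathcal{P}$ on $\BA^1 \times X$ whose fiber at an integer $n$ is $P^n$. For large $n$ the bundle $L^n \otimes \mathcal{P}$ is ample, and its fiber at $n$ is $L_1^n$. \qed

\section{Representations with matching restrictions}\label{sec:matching}

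\subsection{Overview}

Let $\Gamma$ be a connected reductive group with maximal torus $D$, cocharacter lattice $\Lambda$ and Weyl group $W$. Fix a $W$-invariant positive definite integral form on $\Lambda$.

\begin{prop}\label{prop-matching}
Let $H$ be a connected reductive group, and let $\iota_+, \iota_- : H \to \Gamma$ be closed embeddings which send a maximal torus $D_H$ into $D$. Suppose that they induce the same form on the cocharacter lattice of $D_H$. Then $\Gamma$ has a faithful representation $U$ with $\iota_+^*U \simeq \iota_-^*U$.
\end{prop}

This is a statement about formal characters, so we take $k = \BC$ in the proof. A wide Gaussian on the weight lattice has nearly equal restrictions to the two subtori. We truncate it so that it stays a positive combination of irreducible characters, and then correct the exponentially small error.

\subsection{Flats and a convex body}

Put $\mathfrak{a} = \Lambda \otimes \BR$ and $n = \dim \mathfrak{a}$, and view the character lattice $\Lambda^*$ inside $\mathfrak{a}$. A rational subspace $Z \subset \mathfrak{a}$ determines a subtorus $D_Z$. Its character lattice is $p_Z\Lambda^*$, where $p_Z$ is the orthogonal projection. An \emph{arrow} $Z \to Z'$ is a linear isometry taking $Z \cap \Lambda$ onto $Z' \cap \Lambda$. It induces an isomorphism $D_Z \simeq D_{Z'}$. By hypothesis, $\iota_-\iota_+^{-1}$ is an arrow $Z_+ \to Z_-$, where $D_{Z_\pm} = \iota_\pm(D_H)$.

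\begin{lem}\label{lem-flats}
There are finite sets $\CF_d$ of $d$-dimensional rational subspaces, called \emph{flats}, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $0$, $Z_+$ and $Z_-$ are flats, and so is $J^\perp$ for every set $J$ of simple roots.
\item Intersections of flats are flats. If $Z$ is a flat and $Z \to Z'$ is an arrow, then $Z'$ is a flat.
\item For distinct $Z,Z' \in \CF_d$ there is $a(Z,Z') \in \Lambda^* \cap Z'^\perp$ with $Z \cap a(Z,Z')^\perp \in \CF_{d-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\CF_d$ consist of all $Z$ of dimension $d$ with $\covol(Z \cap \Lambda) \le C_d$. This set is finite and stable under arrows. Choose $C_n, C_{n-1}, \ldots, C_0$ in this order. At each step only finitely many subspaces are required to be flats.
\end{proof}

Bounded sets stable under finitely many projections are studied in \cite{Meshulam}. We need one which is also cylindrical near each flat.

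\begin{lem}\label{lem-body}
There are a compact convex set $\Omega \subset \mathfrak{a}$ containing $0$ and a number $\eta > 0$ such that, for every flat $Z$:
\begin{enumerate}[label=(\roman*)]
\item $p_Z\Omega = \Omega \cap Z$.
\item If $m \in \Omega \cap Z$, $v \in Z^\perp$ and $|v| \le \eta$, then $m+v \in \Omega$.
\item Every arrow $Z \to Z'$ takes $\Omega \cap Z$ onto $\Omega \cap Z'$.
\end{enumerate}
In particular, $\Omega$ is a $W$-invariant neighborhood of $0$.
\end{lem}
\begin{proof}
Choose $0 < \epsilon < 1/2$ such that $|p_{Z'}v|^2 \le (1-2\epsilon)|v|^2$ for all flats $Z, Z'$ and all $v \in Z$ orthogonal to $Z \cap Z'$. Define
\[
\Omega = \{ m : |p_Z m|^2 \le 1 - \epsilon^{1+\dim Z} \text{ for all flats } Z\}.
\]
Suppose that $m \in Z$ satisfies the inequalities attached to the flats contained in $Z$. Let $Z' \not\subset Z$ be a flat and put $Z'' = Z \cap Z'$. Then
\[
|p_{Z'}m|^2 \le 2\epsilon|p_{Z''}m|^2 + (1-2\epsilon)|m|^2 \le 1 - 2\epsilon^{2+\dim Z''} \le 1 - 2\epsilon^{1+\dim Z'}.
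\]
So $\Omega \cap Z$ is cut out in $Z$ by the flats contained in $Z$, and the other inequalities hold on it with a uniform margin. All three claims follow.
\end{proof}

\subsection{The truncated Gaussian}

Let $R$ be a large parameter and put $\kappa = sR$. The constant $s>0$ is fixed in Lemma~\ref{lem-positive}. The letters $c, C$ denote positive constants independent of $R$. Define
\[
\theta = \sum_{m \in \Lambda^* \cap R\Omega} e^{-|m|^2/2\kappa}x^m, \qquad \Big\| \sum_m f_m x^m \Big\| = \max_m |f_m|\, e^{|m|^2/2\kappa}.
\]
We use the same norm for Laurent polynomials on $D_Z$ with coefficients in a fixed finite-dimensional algebra. A polynomial depending on $R$ is \emph{negligible} if its norm is $O(e^{-cR})$.

A $W$-invariant polynomial $f$ with exponents in $R\Omega$ is a combination of the irreducible characters with highest weights $\mu \in R\Omega$. By Weyl's formula, the coefficients are
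\[
c_\mu(f) = \sum_{w \in W} \sgn(w) f_{\mu+\rho-w\rho},
\]
where $\rho$ is the half-sum of the positive roots.

\begin{lem}\label{lem-positive}
If $s$ is small enough, then $c_\mu(\theta) \ge R^{-C}e^{-|\mu|^2/2\kappa}$ for all large $R$ and all dominant weights $\mu \in R\Omega$.
\end{lem}
\begin{proof}
Let $J$ be the set of simple roots $\beta$ with $\la \mu,\beta\ra \le \eta' R$. Here $\eta'>0$ is chosen, independently of $\mu$, $R$ and $s$, so that $\mu$ lies within $\eta R/2$ of $J^\perp$. Put $\xi = (\mu+\rho)/\kappa$. Since $|\mu+\rho-w\rho|^2 = |\mu|^2 + 2\la \mu+\rho, \rho-w\rho\ra$, we have
\[
e^{|\mu|^2/2\kappa} c_\mu(\theta) = \sum_{w \,:\, \mu+\rho-w\rho \in R\Omega} \sgn(w)\, e^{\la \xi, w\rho-\rho\ra}.
\]
By Lemma~\ref{lem-body}(i) and (ii), for large $R$ the condition on $w$ depends only on the projection of $w\rho$ to $J^\perp$. So the sum runs over a union of cosets $W_J v$, including $W_J$ itself. Choose each $v$ so that $v\rho$ is $J$-dominant. By Weyl's formula for the Levi subgroup attached to $J$, the coset $W_Jv$ contributes
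\[
\sgn(v)\, \Delta\, \chi^J_{v\rho-\rho}(\exp \xi), \qquad \Delta = \prod_{\beta}(1-e^{-\la \xi,\beta\ra}) \ge R^{-C}.
\]
Here $\beta$ runs over the positive roots of the Levi subgroup, and $\chi^J$ denotes its irreducible characters. The coset $W_J$ contributes $\Delta$. If $v \ne 1$, then $\rho-v\rho$ is a sum of positive roots which includes a simple root outside $J$. As $\xi$ is dominant,
\[
0 < \chi^J_{v\rho-\rho}(\exp\xi) \le \chi^J_{v\rho-\rho}(1)\, e^{-\eta'/s}.
\]
For small $s$, these cosets together contribute at most $\Delta/2$ in absolute value.
\end{proof}

\subsection{Jets along a flat}

Fix an integer $q \ge 1$ and a flat $Z$ of dimension $d$. Let $D[q]$ be the $q$-torsion subgroup. Choose representatives $\zeta \in D[q]$ for the components of $D[q]D_Z$, using $1$ for $D_Z$. Let $A$ be the product, over these $\zeta$, of the algebra of polynomials in $y \in Z^\perp_\BC$ modulo terms of degree $\ge q$. Taylor expansion defines a ring homomorphism
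\[
j_Z : \BC[D] \to \BC[D_Z] \otimes A, \qquad f \mapsto \big(f(\zeta z \exp y)\big)_\zeta.
\]
Thus $j_Z(x^m) = \alpha_m z^{p_Zm}$, where $\alpha_m = (\zeta^m e^{\la m,y\ra})_\zeta$ is a unit of $A$ whose size is polynomially bounded in $|m - p_Zm|$. Let $\omega \in A$ have component $e^{\kappa\la y,y\ra/2}$ at $\zeta=1$ and $0$ elsewhere; the form is extended bilinearly.

\begin{defn}
A polynomial $f$ is \emph{$q$-Gaussian along $Z$} if $j_Z(f) = f|_{D_Z} \otimes \omega$.
\end{defn}

\begin{lem}\label{lem-poisson}
There are polynomials $\theta_Z \in \BC[D_Z]$, compatible with all arrows, such that $j_Z(\theta) - \theta_Z \otimes \omega$ is negligible.
\end{lem}
\begin{proof}
The exponents of $j_Z(\theta)$ lie in $R\Omega \cap p_Z\Lambda^*$. Fix $\bar m$ in this set. Its lifts to $\Lambda^*$ are $m = \bar m + v$, with $v$ in a coset of $\Lambda_0 = \Lambda^* \cap Z^\perp$. The coefficient of $z^{\bar m}$ in the $\zeta$-component of $j_Z(\theta)$ is $e^{-|\bar m|^2/2\kappa}$ times
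\[
\sum_{v \,:\, m \in R\Omega} \zeta^m e^{-|v|^2/2\kappa + \la v,y\ra}.
\]
The omitted terms have $|v| > \eta R$, so restoring them changes the Taylor coefficients by $O(e^{-cR})$. By Poisson summation, the complete sum is
\[
b_Z \sum_\xi \epsilon_\xi\, e^{\kappa \la y+2\pi i\xi,\, y+2\pi i\xi\ra/2}, \qquad b_Z = \frac{(2\pi\kappa)^{(n-d)/2}}{\covol \Lambda_0}.
\]
Here $|\epsilon_\xi|=1$, and $\xi$ runs over a coset of the lattice dual to $\Lambda_0$. The coset depends only on $\zeta$. It contains $0$ exactly when $\zeta=1$, and then $\epsilon_0=1$. The terms with $\xi \ne 0$ contribute $O(e^{-cR})$, uniformly in $\bar m$. So we may take
\[
\theta_Z = b_Z \sum_{\bar m \in R\Omega \cap p_Z\Lambda^*} e^{-|\bar m|^2/2\kappa}z^{\bar m}.
\]
Compatibility with arrows follows from Lemma~\ref{lem-body}(iii) and the identity $\covol \Lambda_0 = \covol(\Lambda^*)\covol(Z\cap\Lambda)$.
\end{proof}

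\begin{lem}\label{lem-divide}
Fix $\delta = \prod_i (x^{b_i}-1)$, where $b_i \in \Lambda^*$ and $p_Zb_i \ne 0$. Let $h \in \BC[D_Z]\otimes A$ be negligible, have exponents in $R\Omega$, and be divisible by $j_Z(\delta)$. Then for large $R$ there is a negligible multiple $g \in \BC[D]$ of $\delta$, with exponents in $R\Omega$, such that $j_Z(g) = h$.
\end{lem}
\begin{proof}
Suppose first that $h = (\alpha z^b-1)h'$, where $\alpha z^b - 1$ is one factor of $j_Z(\delta)$. On each line parallel to $b$, the two extreme terms of this product cannot cancel. So if $m$ is an exponent of $h'$, then $m$ and $m+b$ lie in the convex hull of the exponents of $h$. Moreover,
\[
h'_m = -\sum_{l \ge 0} \alpha^l h_{m-lb} = \sum_{l \ge 1}\alpha^{-l}h_{m+lb}.
\]
Each sum has $O(R)$ nonzero terms, and in one of them all indices have length at least $|m|$. Hence $\|h'\| \le R^C\|h\|$. Repeating the argument, we find that $h'' = h/j_Z(\delta)$ is negligible. Each of its exponents remains in $R\Omega$ after adding any subsum of the $p_Zb_i$.

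The algebra $A$ is the coordinate ring of a finite subscheme of $D/D_Z$. It is therefore spanned by finitely many $\alpha_v$ with $v \in \Lambda^* \cap Z^\perp$. Also, each element of $p_Z\Lambda^*$ has a lift to $\Lambda^*$ at bounded distance from $Z$. So we can lift $h''$, term by term, to a negligible $g' \in \BC[D]$ whose exponents project to those of $h''$ and lie at bounded distance from $Z$.

Put $g = \delta g'$. Its exponents lie in $R\Omega$ by Lemma~\ref{lem-body}(ii). It is negligible because a bounded shift of an exponent of size $O(R)$ changes $|m|^2/2\kappa$ by $O(1)$.
\end{proof}

\subsection{Correcting the error}

\begin{lem}\label{lem-correct}
Fix $d$ and $q$. For large $R$ there is $f \in \BC[D]$, with exponents in $R\Omega$, such that:
\begin{enumerate}[label=(\roman*)]
\item $f-\theta$ is negligible.
\item $f$ is $q$-Gaussian along every $Z \in \CF_d$.
\item $f(\gamma z) = f(z)$ on $D_Z$, for every $Z \in \CF_d$ and every arrow $\gamma$ out of $Z$.
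\end{enumerate}
\end{lem}
\begin{proof}
We induct on $d$, for all $q$ at once. For $Z \in \CF_d$ put
\[
\delta_Z = \prod_{Z' \in \CF_d,\ Z' \ne Z} (x^{q\,a(Z,Z')}-1)^q.
\]
Then $j_{Z'}(\delta_Z)=0$ for all other $Z' \in \CF_d$. Let $\bar\delta_Z$ be the restriction of $\delta_Z$ to $D_Z$. By Lemma~\ref{lem-flats}(iii), the components of its zero locus have the form $\zeta'D_{Z''}$, where $Z'' \in \CF_{d-1}$ and $\zeta' \in D_Z$ has finite order. Choose $q' \ge q + q^2|\CF_d|$ divisible by $q$ and by the orders of all these $\zeta'$. Let $f$ be given by the lemma for $(d-1,q')$. If $d=0$, take $f=\theta$.

For $Z \in \CF_d$, let $f_Z$ be the average of $f \circ \gamma$ over the finitely many arrows $\gamma$ out of $Z$. The $f_Z$ are compatible with arrows. Put
\[
h_Z = f_Z \otimes \omega - j_Z(f).
\]
Its exponents lie in $R\Omega$ by Lemma~\ref{lem-body}. It is negligible by Lemma~\ref{lem-poisson}, since $j_Z$ and multiplication by $\omega$ increase norms by at most $R^C$.

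We claim that $j_Z(\delta_Z)$ divides $h_Z$. For $d=0$ this is trivial, as $\delta_Z=1$. In general $(\bar\delta_Z - j_Z(\delta_Z))^q=0$, so $j_Z(\delta_Z)$ divides $\bar\delta_Z^q$. It therefore suffices to show that each Taylor coefficient of each $\zeta$-component of $h_Z$ vanishes to order at least $q'-q$ along each $\zeta'D_{Z''}$. There are three cases.
\begin{itemize}
\item Let $\zeta \ne 1$. The $\zeta$-component of $\omega$ is zero. Since $\zeta\zeta' \notin D_{Z''}$, the polynomial $f$ vanishes to order $q'$ along $\zeta\zeta'D_{Z''}$.
\item Let $\zeta=1$ and $\zeta' \notin D_{Z''}$. For every arrow $\gamma$ out of $Z$, including the identity, $f$ vanishes to order $q'$ along $\gamma(\zeta')D_{\gamma Z''}$. So both terms of $h_Z$ vanish to the required order.
\item Let $\zeta=1$ and $\zeta' \in D_{Z''}$. Write $z = z''\exp y'$, with $z'' \in D_{Z''}$ and $y' \in Z_\BC$ orthogonal to $Z''$. Modulo terms of degree $\ge q'$ in $(y',y)$, the induction hypothesis gives
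\begin{align*}
f(z\exp y) &\equiv f(z'')\,e^{\kappa(\la y',y'\ra + \la y,y\ra)/2},\\
f(\gamma z) &\equiv f(\gamma z'')\,e^{\kappa\la \gamma y',\gamma y'\ra/2} = f(z'')\,e^{\kappa\la y',y'\ra/2}.
\end{align*}
So the two terms of $h_Z$ agree to the required order.
\end{itemize}
This proves the claim. Lemma~\ref{lem-divide} now gives negligible multiples $g_Z$ of $\delta_Z$ with $j_Z(g_Z)=h_Z$. The polynomial $f + \sum_Z g_Z$ has image $f_Z \otimes \omega$ under each $j_Z$, so it satisfies (i)--(iii).
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop-matching}}

Apply Lemma~\ref{lem-correct} with $d = \dim D_H$ and $q=1$, and average $f$ over $W$. By (iii), averaging does not change the restrictions to flats of dimension $d$. So $f\circ\iota_+ = f\circ\iota_-$ on $D_H$. Since $f-\theta$ is negligible and $|\mu+\rho-w\rho| \ge |\mu|$, Lemma~\ref{lem-positive} shows that $\operatorname{Re} c_\mu(f) > 0$ for all dominant $\mu \in R\Omega$, once $R$ is large.

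The equation $f\circ\iota_+ = f\circ\iota_-$ is a homogeneous linear system over $\BQ$ in the $c_\mu$. It has a positive real solution, hence a positive integral one. This solution is the character of a representation $U$ with $\iota_+^*U \simeq \iota_-^*U$. Every irreducible representation with highest weight in $R\Omega$ occurs in $U$, so $U$ is faithful for large $R$. \qed

\section{A periodic amalgam of special linear groups}\label{sec:cubes}

\subsection{Overview}

Let $G$ be any linear algebraic group, let $V$ be a $G$-module of finite dimension at least $2$, and let $\psi_1,\ldots,\psi_r$ be characters of $G$. For $m \in \BZ^r$ and finite $C \subset \BZ^r$, put
\[
V_m = V \otimes \psi_1^{2m_1}\cdots\psi_r^{2m_r}, \qquad V_C = \bigoplus_{m \in C}V_m.
\]
Let $\tau_m : V_C \to V_{C+m}$ be the shift. It commutes with $G$ up to scalars. The group $G$ acts on $\SL(V_C)$ by conjugation. If $C' \subset C$, then $\SL(V_{C'}) \subset \SL(V_C)$ by extension by the identity. A \emph{cube} is a translate of $\square = \{0,1\}^r$, and a \emph{face} is a nonempty intersection of cubes.

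\begin{prop}\label{prop-amalgam}
There are a finite-dimensional $G$-module $N$, an action $m \mapsto u^m$ of $\BZ^r$ on $N$ commuting with $G$, and injective $G$-equivariant homomorphisms $\varrho_C : \SL(V_C) \to \GL(N)$ for all faces $C$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\varrho_C$ restricts to $\varrho_{C'}$ whenever $C' \subset C$.
\item $\varrho_{C+m}(\tau_m h\tau_m^{-1}) = u^m\varrho_C(h)u^{-m}$.
\end{enumerate}
\end{prop}

\subsection{Inverting a cocharacter}

Let $N$ be a nontrivial representation of $\SL_2$, and let $\lambda : \gm \to \GL(N)$ be the action of the diagonal torus.

\begin{lem}\label{lem-invert}
There are a faithful representation $U$ of $\GL(N)\times\gm$ and an element $a \in \GL(U)$ such that:
\begin{enumerate}[label=(\roman*)]
\item $a\,(\lambda(t),t)\,a^{-1} = (\lambda(t)^{-1},t)$.
\item $a$ commutes with the centralizer of $\SL_2$ in $\GL(N)$, and with every perfect subgroup of $\GL(N)$ which centralizes $\lambda$.
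\end{enumerate}
\end{lem}
\begin{proof}
Let $N = \bigoplus N_l$ be the weight decomposition and $e$ the greatest common divisor of the weights. Put
\[
H_0 = \Big\{ (h_l) \in \prod \GL(N_l) : \prod \det(h_l)^{l/e} = 1 \Big\}.
\]
This is the kernel of a primitive character, so it is connected and reductive. It contains the perfect subgroups in (ii). It also contains the centralizer of $\SL_2$, whose elements satisfy $\det h_l = \det h_{-l}$.

Embed $H_0 \times \gm$ in $\GL(N)\times\gm$ by $\iota_\pm(h,t) = (h\lambda(t)^{\pm1},t)$. Use the standard form on the cocharacters of the diagonal torus. A diagonal cocharacter $x$ of $H_0$ is orthogonal to $\lambda$. Hence both embeddings give $(x,b)$ the squared length $|x|^2 + b^2|\lambda|^2 + b^2$. Proposition~\ref{prop-matching} provides $U$, and we let $a$ be an isomorphism $\iota_+^*U \to \iota_-^*U$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-amalgam}}

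Write $V_\square = V \otimes (k^2)^{\otimes r}$, where the basis vectors indexed by $0$ and $1$ have weights $-1$ and $1$ for the diagonal torus $\gm \subset \SL_2$. The groups
\[
K_j = \GL(V) \times \gm^j \times \SL_2^{r-j} \qquad (0 \le j \le r)
\]
act on $S = \SL(V_\square)$ by conjugation. The action of $G$ on $S$ factors through the map $G \to K_r$ given by $V$ and the $\psi_i$. Let $S_i^0, S_i^1 \subset S$ be the subgroups attached to the faces $m_i=0$ and $m_i=1$ of $\square$, and let $\sigma_i : S_i^0 \to S_i^1$ be the shift. It is conjugation by the standard Weyl element $w_i$ of the $i$-th copy of $\SL_2$.

By induction on $j$, we construct a representation $N$ of $S \rtimes K_j$, faithful on $S$, and pairwise commuting elements $u_1,\ldots,u_j \in \GL(N)$ which commute with $K_j$ and satisfy
\begin{equation}\label{eq-shift}
u_i h u_i^{-1} = \sigma_i(h) \qquad (h \in S_i^0).
\end{equation}
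For $j=0$, take $N = V_\square$.

Given the data for $j-1$, apply Lemma~\ref{lem-invert} to the $j$-th copy of $\SL_2$. Map $S \rtimes K_j$ to $\GL(N)\times\gm$ by the given representation and the projection to the $j$-th copy of $\gm$. This makes $U$ a representation of $S \rtimes K_j$, on which that copy of $\gm$ acts by $(\lambda(t),t)$. The elements $u_1,\ldots,u_{j-1}$ act on $U$ through $\GL(N)$ and keep their properties. Set
\[
u_j = w_j a \in \GL(U).
\]
The elements $u_1,\ldots,u_{j-1}$ and the other factors of $K_j$ centralize the $j$-th copy of $\SL_2$. So they commute with $w_j$ and with $a$, hence with $u_j$. Conjugation by $a$ sends $(\lambda(t),t)$ to $(\lambda(t)^{-1},t)$, and conjugation by $w_j$ sends it back. Thus $u_j$ commutes with all of $K_j$. Finally, $S_j^0$ is perfect and centralizes $\lambda$, so it commutes with $a$. This gives \eqref{eq-shift} for $i=j$. Replacing $N$ by $U$ completes the induction.

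Now take $j=r$. Write $\varrho$ for the action of $S$ and put $u^m = \prod u_i^{m_i}$. For a face $C \subset \square+m$, define
\[
\varrho_C(h) = u^m\varrho(\tau_m^{-1}h\tau_m)u^{-m}.
\]
Any two cubes containing $C$ are joined by a chain of cubes containing $C$, in which neighbors differ by a standard basis vector. By \eqref{eq-shift} and the commutativity of the $u_i$, the definition is therefore independent of $m$. Properties (i) and (ii) follow. \qed

\section{Equivariant vector bundles}\label{sec:bundles}

\subsection{Sections with bounded support}

Until \ref{ss:main}, let $G$ be connected and let $X$ be as in Proposition~\ref{prop-twisted}.

\begin{lem}\label{lem-sections}
There are $V,\psi_1,\ldots,\psi_r$ as in Section~\ref{sec:cubes}, an equivariant finite \'etale cover $X_1 \to X$, an equivariant $\BZ^r$-torsor $\pi : Y \to X_1$, a line bundle $L$ on $X_1$ with a linearization of $\pi^*L$, and a map $s_0 : \pi^*L^{-1} \to V\otimes\oh_Y$, whose translates $s_m = m\cdot s_0$ have the following properties.
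\begin{enumerate}[label=(\roman*)]
\item $s_m$ is $G$-equivariant as a map to $V_m \otimes \oh_Y$.
\item Every point of $Y$ has a neighborhood on which $s_m=0$ for all $m$ outside some cube.
\item For every closed point $x \in X_1$ there are $y \in \pi^{-1}(x)$ and $\ell \in V^*$ such that $\ell s_0(y) \ne 0$ and $\pi(\{\ell s_0 \ne 0\})$ lies in an affine open subset of $X_1$.
\end{enumerate}
\end{lem}
\begin{proof}
Take an ample $L$ on $X$ with a twisted linearization on $\varpi : Y \to X$, and identify $M$ with $\BZ^r$. Let $\varpi_!\oh_Y \subset \varpi_*\oh_Y$ consist of the sections which, \'etale locally on $X$, vanish on all but finitely many sheets. It is quasi-coherent, and summing over the sheets is a surjection onto $\oh_X$.

Cover $X$ by finitely many affine opens $X_{f_i}$, with the $f_i$ sections of one power of $L$. Over $X_{f_i}$ choose a section of $\varpi_!\oh_Y$ with sum $1$. Multiplying by a high power of $f_i$, we obtain global sections $\sigma_i$ of $L^n \otimes \varpi_!\oh_Y$ with $\varpi(\{\sigma_i \ne 0\}) = X_{f_i}$. This sheaf is $G$-equivariant, so the $\sigma_i$ lie in a finite-dimensional $G$-module $B$ of sections. Evaluation gives an equivariant map
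\[
s' : \varpi^*L^{-n} \to V'\otimes\oh_Y, \qquad V' = B^*\oplus k^2,
\]
whose second component is zero. Its translate by a character $m \in M$ is equivariant as a map to $V' \otimes m^{-n}\otimes\oh_Y$.

The support $\Sigma$ of $s'$ is quasi-compact. Since $Y\times_XY = M \times Y$, only finitely many translates of $\Sigma$ meet any quasi-compact subset of $Y$. Choose an even $q>0$ such that $m\Sigma\cap\Sigma \ne \emptyset$ implies $|m_i| \le q$ for all $i$. Put $X_1 = Y/qM$, and use the pullback of $L^n$. Let $s_0$ be the direct sum of the $m\cdot s'$ for $m \in \{0,\ldots,q-1\}^r$, and let $V$ be the sum of their target modules.

Now identify $qM$ with $\BZ^r$. Property (i) holds for suitable $\psi_i$ because $q$ is even. Property (ii) holds by the choice of $q$. For (iii), take $\ell s_0$ to be a suitable translate of some $\sigma_i$, and note that the preimage of $X_{f_i}$ in $X_1$ is affine.
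\end{proof}

\subsection{Gluing the associated graded bundles}

\begin{prop}\label{prop-frame}
There is a $G$-equivariant vector bundle $E$ on $X_1$ whose frame bundle $\Fr(E)$ is quasi-affine.
\end{prop}
\begin{proof}
For a face $C$, let $Y_C$ be the largest open subset of $Y$ on which $s_m=0$ for all $m \notin C$. These sets are $G$-stable and cover $Y$. By Lemma~\ref{lem-sections}(iii), the $s_m$ have no common zero. So $Y_C \cap Y_{C'} = Y_{C\cap C'}$, which is empty if $C\cap C'$ is. On $Y_C$, the map $s = (s_m)$ embeds $\pi^*L^{-1}$ as a subbundle of $V_C\otimes\oh$. Let $Q_C$ be the quotient, and put
\[
F_C = \pi^*L^{-1} \oplus Q_C.
\]
There is a canonical isomorphism $\det F_C \simeq \det V_C\otimes\oh$. Let $P_C$ be the $\SL(V_C)$-torsor of isomorphisms $p : V_C\otimes\oh \to F_C$ of determinant $1$. Using Proposition~\ref{prop-amalgam}, define
\[
E_C = P_C \times^{\SL(V_C)} N.
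\]

If $C' \subset C$, then $F_C = F_{C'} \oplus (V_{C\smallsetminus C'}\otimes\oh)$ on $Y_{C'}$. By Proposition~\ref{prop-amalgam}(i), the map $p \mapsto p\oplus\mathrm{id}$ induces an isomorphism $E_{C'} \simeq E_C|_{Y_{C'}}$. These isomorphisms are transitive, so the $E_C$ glue to a bundle on $Y$. The groups $G$ and $\BZ^r$ act on it by
\[
g\cdot[p,e] = [g\,p\,g^{-1},\, ge], \qquad m\cdot[p,e] = [m\,p\,\tau_m^{-1},\, u^me].
\]
Here $m : F_C \to F_{C+m}$ is induced by $\tau_m$ and the action on $Y$. The formulas are well defined by the equivariance of $\varrho_C$ and by Proposition~\ref{prop-amalgam}(ii). The commutator of $g$ and $m$ is the same scalar on $V_C$ and on $F_C$, so it acts trivially on $P_C$. Since $u^m$ commutes with $G$, the two actions commute. Hence the bundle descends to a $G$-equivariant bundle $E$ on $X_1$.

Next we construct endomorphisms of $E$. For $\ell \in V^*$ and $v \in V$, let $\phi$ be the endomorphism of $V_C$ given by $v' \mapsto \ell(v')v$ on every summand. The composition
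\[
\pi^*L^{-1} \xrightarrow{s} V_C\otimes\oh \xrightarrow{\phi} V_C\otimes\oh \to Q_C
\]
is a section of $\mathfrak{sl}(F_C)$, the adjoint bundle of $P_C$. These sections are compatible with inclusions and translations of faces. Applying the injective maps $d\varrho_C$, we get an endomorphism $\Theta$ of $E$. It is nonzero at $\pi(y)$ exactly when $\phi(s(y)) \notin k\cdot s(y)$. In particular, its nonvanishing locus lies in $\pi(\{\ell s_0\ne0\})$.

Given a closed point $x \in X_1$, take $y$ and $\ell$ as in Lemma~\ref{lem-sections}(iii), and take $v \notin k\cdot s_0(y)$. Looking at the summand $V_0$, we see that $\Theta(x) \ne 0$. Also, $\Theta$ vanishes at all points outside some affine open set $X_2 \subset X_1$. The matrix entries of $\Theta$ are functions $f$ on $\Fr(E)$. Each set $\{f\ne0\}$ is a principal open subset of the affine scheme $\Fr(E)|_{X_2}$, and together they contain the fiber over $x$. So $\Fr(E)$ is covered by affine nonvanishing loci of global functions, which means that it is quasi-affine.
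\end{proof}

\subsection{The main result}\label{ss:main}

\begin{theorem}\label{thm-main}
Let a linear algebraic group $G$ act on a quasi-projective scheme $X$ over an algebraically closed field of characteristic zero. Suppose that $G$ is reductive or that $X$ is seminormal. Then every $G$-equivariant coherent sheaf on $X$ is a quotient of a $G$-equivariant vector bundle.
\end{theorem}
\begin{proof}
The resolution property descends along a finite \'etale cover $f$ of stacks. Indeed, a surjection $E' \to f^*F$ from a vector bundle gives surjections $f_*E' \to f_*f^*F \to F$, the second being the trace. So we may replace $G$ by its identity component, and then $X$ by $X_1$. Now
\[
[X_1/G] = [\Fr(E)/(G\times\GL(N))],
\]
and we finish as in \cite{Thomason} and \cite[\S 3]{Totaro}. An equivariant coherent sheaf on the quasi-affine scheme $\Fr(E)$ is generated by finitely many global sections. They lie in a finite-dimensional submodule $B$ of the space of sections, and the sheaf is a quotient of $B\otimes\oh$.
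\end{proof}

\section{An application and a counterexample}\label{sec:appl}

\subsection{Associated bundles}

Gross \cite{Gross}, extending \cite[Theorem 1.1]{Totaro}, proved that a noetherian stack with affine stabilizers has the resolution property if and only if it is the quotient of a quasi-affine scheme by some $\GL_n$.

\begin{cor}
Let $G$ and $X$ be as in Theorem~\ref{thm-main}.
\begin{enumerate}[label=(\roman*)]
\item $[X/G]$ is the quotient of a quasi-affine scheme by some $\GL_n$.
\item If $S$ is a scheme of finite type with the resolution property and $P \to S$ is a $G$-torsor, then the algebraic space $P\times^GX$ has the resolution property.
\end{enumerate}
\end{cor}
\begin{proof}
Part (i) follows from Gross's theorem. For (ii), the map $P\times^GX \to S\times[X/G]$ is a base change of the diagonal of $BG$, so it is affine. By (i), we get a quasi-affine map $P\times^GX \to S\times B\GL_n$. A coherent sheaf on the target is a finite sum of tensor products of sheaves on $S$ with representations, so the target has the resolution property. This property passes to the source of a quasi-affine map $f$, because $f^*f_*F \to F$ is surjective.
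\end{proof}

For instance, (ii) applies to bundles whose fiber is the degenerate abelian surface of Example~\ref{ex-planes} and whose structure group is $\gm^2$.

\subsection{Ample families}

\begin{prop}\label{prop-counter}
There is a reduced, non-separated scheme $X$ of finite type, with an ample family of line bundles and a $\gm$-action, such that $[X/\gm]$ does not have the resolution property.
\end{prop}
\begin{proof}
Let $H=\gm$ act on $B = \BA^3$ so that the coordinates $x_1,x_2,y$ have degrees $1,1,-1$. Let $X$ be the quotient by $H$ of the variety of nonzero triples $(v_i)_{i \in \BZ/3} \in B^3$ with at least one $v_i$ equal to zero. The coordinates are sections of $\oh(\pm1)$. Their nonvanishing loci are affine and cover $X$, so $\oh(\pm1)$ is an ample family.

Let $X_i \subset X$ be the component on which $v_{i+2}=0$. Then $X$ is obtained by gluing the $X_i$ along the disjoint closed subschemes $Z_i = X_{i-1}\cap X_i \simeq (B\smallsetminus0)/H$. Let $\gm$ act on $X_i$ by $z\cdot[v_i:v_{i+1}] = [v_i:z\cdot v_{i+1}]$, using the action of $H$ on $B$. This fixes $Z_i$ and $Z_{i+1}$ pointwise, so it defines an action on $X$.

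Let $E$ be an equivariant vector bundle on $X$. In degrees at most $2$, the rational equivariant Chow rings \cite{EG} of $X_i$ and $Z_i$ agree with $\BQ[h,t]$. Here $h$ is the class of $\oh(1)$, linearized trivially along $Z_i$, and $t$ comes from $\gm$. With a suitable sign for $t$, restriction from $X_i$ to $Z_{i+1}$ sends $h$ to $h-t$. Write $\ch_2(E|_{Z_i}) = \alpha_ih^2+\beta_iht+\gamma_it^2$. Then $\alpha_{i+1}=\alpha_i$ and $\beta_{i+1}=\beta_i-2\alpha_i$. Going around the cycle gives $\alpha_0=0$.

Now forget the $\gm$-action. The bundle $E|_{Z_0}$ corresponds to a graded reflexive $k[x_1,x_2,y]$-module, which has projective dimension at most $1$. Invert the functions of degree zero which do not vanish at the origin, and take a minimal graded free resolution
\[
0 \to \bigoplus_i \oh(a_i) \xrightarrow{\Phi} \bigoplus_j\oh(b_j).
\]
The equivariant $K$-class of the module is determined by its derived fiber at the origin. Hence $\sum b_j^2-\sum a_i^2 = 2\alpha_0=0$.

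The matrix $\Phi$ is injective at $(1,0,0)$, and by minimality its nonzero entries at that point have positive degree. So there is an injection $\sigma$ of index sets with $b_{\sigma(i)}>a_i$. Using $(0,0,1)$, we get an injection $\sigma'$ with $b_{\sigma'(i)}<a_i$. Use $\sigma$ when $a_i\ge0$ and $\sigma'$ when $a_i<0$. This matches the $a_i$ with distinct $b_j$ of strictly larger absolute value. It follows that there are no $a_i$ and that all $b_j$ vanish.

Thus every equivariant vector bundle on $X$ is trivial on the projective line $\{y=0\}\subset Z_0$. This line is closed in $X$ and fixed pointwise. Its tautological bundle $\oh_{\BP^1}(-1)$ is therefore an equivariant coherent sheaf on $X$ which is not a quotient of an equivariant vector bundle.
\end{proof}

\end{document}
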